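\documentclass{amsart}
\usepackage{amssymb,mathtools}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\BB}{\mathbb B}
\newcommand{\calS}{\mathcal S}
\newcommand{\calH}{\mathcal H}
\newcommand{\calM}{\mathcal M}
\newcommand{\calE}{\mathcal E}
\newcommand{\calF}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ord}{Ord}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Harmonic Maps to Orbit Spaces]{Rectifiability of the Singular Set for Harmonic Maps to Orbit Spaces and Stratified Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
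\subjclass[2020]{Primary 58E20; Secondary 53C43, 35B60, 57S15}

\begin{abstract}
We prove a regularity theorem for energy minimizing maps from an $n$-dimensional Riemannian domain into the quotient of a closed Riemannian manifold by a compact group of isometries. Outside a closed, countably $(n-2)$-rectifiable set, such a map is smooth and takes values in a single orbit type stratum. We also obtain Minkowski bounds for the preimages of the other strata and a strong unique continuation theorem. These results come from a theorem for stratified targets with iterated edge metrics, which requires no curvature bound. In that generality the singular set is countably $(n-1)$-rectifiable. Both dimensions are sharp.
\end{abstract}

\maketitle

\section{Introduction}

A harmonic map into a singular space satisfies a classical equation only where it stays in a smooth part of the target, so a basic task is to bound the set where it does not. Almgren \cite{alm} proved that this set has codimension two when the target is a symmetric product of Euclidean space, and Gromov and Schoen \cite{gs} proved the same for locally finite Euclidean buildings. The set is now known to be rectifiable, by \cite{dmsv,kw} in the first case and by \cite{dees,bd} in the second. Similar results hold for the cones arising in the theory of liquid crystals \cite{hl,alp}. Near a singular point, each of these targets is the metric product of a Euclidean space and a cone. The component of the map in the cone is then a minimizer itself, and its frequency is monotone.

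Less is known when the product structure is only approximate. Daskalopoulos and Mese \cite{dm} obtained the codimension-two bound for non-positively curved DM-complexes, and Stoner and Sun \cite{ss} proved rectifiability of the singular strata in that setting. These works use the Lipschitz continuity of the map, which comes from the curvature assumption. They also use the smooth totally geodesic manifolds that cover the target.

Neither tool is available for an orbit space $M/G$, where a compact Lie group $G$ acts isometrically on a connected Riemannian manifold $M$. This class contains the quotient orbifolds, symmetric products of manifolds, and spaces of shapes and of covariance matrices. The components of the orbit type sets divide $M/G$ into smooth strata. Positive curvature concentrates along the singular strata, and minimizers need not be unique, Lipschitz, or even continuous.

For $n=1$, Kleiner's isotropy lemma \cite{kle} says that the interior of a minimizing geodesic lies in one stratum. For $n\geq2$ and curved $M$, the strongest results we know concern symmetric products. There Hirsch \cite{hir} and Hirsch, Stuvard, and Valtorta \cite{hsv} showed that the set of discontinuities is $(n-3)$-rectifiable. They do not estimate the set where the orbit type changes. To our knowledge it was open, even for orbifolds, whether that set has measure zero, and whether a minimizer can lie in a singular stratum on an open set and then leave it. The following theorem answers both questions.

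Throughout, $\Omega$ is a connected Riemannian manifold of dimension $n\geq2$, and \emph{minimizing} means locally energy minimizing in $W^{1,2}_{\rm loc}$. A point is \emph{regular} for $u$ if it has a neighborhood on which $u$ is continuous and takes values in one stratum. The remaining points form the closed set $\calS(u)$.

\begin{theorem}\label{thm:orbit}
Let $u:\Omega\to M/G$ be minimizing. Assume that $M$ is closed, or that $M$ is a Euclidean space with a linear action, or that $u$ is continuous. Then $\calS(u)$ is countably $(n-2)$-rectifiable, and $u$ is a smooth harmonic map from $\Omega\setminus\calS(u)$ into a single stratum of $M/G$.
\end{theorem}

For instance, the positive semidefinite $m\times m$ matrices with the Bures--Wasserstein distance form the orbit space $\RR^{m\times m}/O(m)$ (see \cite{bjl}), and the orbit type is the rank. Hence a minimizing map into this space has constant rank outside a closed, countably $(n-2)$-rectifiable set.

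The proof uses only the form of the metric near the strata. It applies to a class of stratified spaces that we call \emph{edge spaces} (Definition \ref{def:edge}). Such a space is \emph{narrow} if, in each link, any two points are joined by a path of length less than $\pi$. Orbit spaces are narrow. Branched covers such as the singular Gromov--Thurston manifolds are edge spaces which are not narrow.

\begin{theorem}\label{thm:edge}
Let $u:\Omega\to X$ be a minimizing map into an edge space, where $X$ is compact or $u$ is continuous. Put $k=n-2$ if $X$ is narrow and $k=n-1$ otherwise. Let $\Omega_c$ be the largest open set on which $u$ is continuous. Then $\calH^{n-2}(\Omega\setminus\Omega_c)=0$, and the following hold.
\begin{enumerate}
\item[(i)] $\calS(u)$ is countably $k$-rectifiable.
\item[(ii)] If $S$ is a stratum and $A\subset\Omega_c\cap\calS(u)\cap u^{-1}(S)$ is compact, then $|B_r(A)|\leq Cr^{n-k}$ for all small $r$.
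\item[(iii)] Suppose that $x\in\Omega_c$, that $u(x)$ lies in the stratum $S$, and that $\int_{B_r(x)}\dist^2(u,S)=O(r^m)$ for every $m$. Then $u$ maps a neighborhood of $x$ into $S$. If $S$ is closed, then $u(\Omega_c)\subset S$.
\item[(iv)] If $X$ is narrow, then $u$ is a smooth harmonic map from $\Omega\setminus\calS(u)$ into a single stratum.
\end{enumerate}
\end{theorem}

The constant in (ii) depends on $u$ and $A$. We do not claim that all of $\calS(u)$ has locally finite $\calH^k$ measure.

The global theorems follow from local ones. In a chart we write $u=(V,v)$, where $V$ takes values in a stratum and the \emph{singular component} $v$ takes values in the transverse cone. The idea of studying the frequency of $v$ alone is due to \cite{dm}. As in \cite{ss}, we apply the smoothed frequency of \cite{dmsv} to $v$ and use its pinching to bound the mean flatness. The covering arguments follow Naber and Valtorta \cite{nv} and \cite{dmsv}.

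The main difficulty is that $V$ is only H\"older continuous. The errors in the frequency formula for $v$ are therefore superlinear in the frequency, and the formula cannot exclude vanishing of infinite order. To exclude it, we subtract from $V$ a smooth harmonic map $w$, chosen anew at each scale. This map plays the part of Almgren's center manifold. The difference $V-w$ is smaller than $v$ by a power, and $(V-w,v)$ satisfies a three-ball inequality whose constant is almost one. The gain in the power exceeds the loss in the constant, so the inequality can be iterated. We derive it from inner and outer variations alone, as Halavati and Spolaor \cite{hs} did for their Carleman estimates for $Q$-valued maps. Iteration over thin annuli was used for a different unique continuation problem by Sz\'ekelyhidi \cite{sze}.

A second difficulty is to compare frequencies at different centers. We avoid differentiating in the center by treating a point and its frequency together as a vector in $\RR^{n+1}$.

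\subsection{Outline of this paper}
\begin{itemize}
\item In Section \ref{sec:prelim}, we define edge spaces and show that orbit spaces are narrow edge spaces.
\item In Section \ref{sec:split}, we prove H\"older estimates and show that $v$ is almost minimizing.
\item In Section \ref{sec:order}, we study the smoothed order of $v$.
\item In Section \ref{sec:uc}, we prove that $v$ has finite order unless it is constant.
\item In Sections \ref{sec:hom} and \ref{sec:flat}, we show that pinching controls the flatness of the zero set of $v$.
\item In Section \ref{sec:main}, we prove the local theorem and deduce Theorems \ref{thm:orbit} and \ref{thm:edge}.
\item The Appendix contains the covering arguments.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}
This section describes the targets and the calculus for Sobolev maps into them. The letters $c,C$ denote positive constants which may change from line to line.

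\subsection{Cones and edge spaces}
The cone $Y=C(L)$ over a compact metric space $L$ consists of the points $\rho\omega$, with $\rho\geq0$ and $\omega\in L$. Its distance is given by
\[
d^2(\rho\omega,\rho'\omega')=\rho^2+\rho'^2-2\rho\rho'\cos\min\{d(\omega,\omega'),\pi\}.
\]
We denote the cone point by $O$, put $|v|=d(v,O)$, and write $\lambda v$ for the dilation of $v$. By convention $C(\varnothing)=\{O\}$. Radial projection onto a ball about $O$ is $1$-Lipschitz.

If $\Sigma\subset L$ is a Riemannian manifold, then $(0,\infty)\Sigma$ carries the metric $d\rho^2+\rho^2g_\Sigma$. We identify its tangent spaces along each ray isometrically, by means of the dilations. The letter $v$ also denotes the tangent vector $\rho\partial_\rho$ at $v$.

The next definition is a variant of that of an iterated edge metric \cite{acm}.

\begin{definition}\label{def:edge}
The empty set is the only edge space of depth $-1$. An \textbf{edge space} of depth at most $m$ is a separable metric space $X$, partitioned into connected smooth Riemannian manifolds $(S,g)$ called \textbf{strata}, with the following property. Let $p$ lie in a stratum of dimension $j$. Then there are a compact edge space $L$ of depth at most $m-1$, called the \textbf{link}, and a homeomorphism from $B^j_{\rho_0}\times\{v\in C(L):|v|<\rho_0\}$ onto an open neighborhood of $p$. This \textbf{chart} sends $(0,O)$ to $p$ and satisfies:
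\begin{enumerate}
\item[(E1)] It maps $B^j_{\rho_0}\times\{O\}$, and $B^j_{\rho_0}\times(0,\rho_0)\Sigma$ for each stratum $\Sigma$ of $L$, diffeomorphically onto open subsets of strata.
\item[(E2)] The ratio of the distance of $X$ to the product distance tends to $1$ as both points tend to $(0,O)$.
\item[(E3)] There is a smooth metric $h$ on $B^j_{\rho_0}$, Euclidean at $0$, such that the squared length of a tangent vector $(a,b)$ at $(V,\rho\omega)$ is
\begin{equation}\label{eq:metric}
h_V(a,a)+|b|^2+K,\qquad K=\rho^2K_1(a,a)+\rho K_2(a,b)+\rho K_3(b,b).
\end{equation}
For fixed $\omega$, the bilinear forms $K_i$ are $C^1$ functions of $(V,\rho)$, with $C^1$ norms bounded independently of $\omega$.
\end{enumerate}
A product $\RR^j\times C(L)$, with $L$ a compact edge space, is a \textbf{model cone}.
\end{definition}

By induction on the depth, the partition is locally finite. The stratum of $p$ meets the chart exactly in $\{v=O\}$, since the other pieces have larger dimension. We always shrink charts so that they are bi-Lipschitz.

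Cones over closed Riemannian manifolds are edge spaces. So are hyperbolic cone-manifolds with smooth singular locus, whose metric has the local form $\cosh^2\!\rho\;h+d\rho^2+\sinh^2\!\rho\,d\vartheta^2$. The latter are narrow when the cone angles are less than $2\pi$.

\subsection{Orbit spaces}
\begin{lemma}\label{lem:orbit}
Every orbit space $M/G$ is a narrow edge space. If the action is linear, then $M/G$ is a model cone.
\end{lemma}
\begin{proof}
We use induction on $\dim M$. Let $p\in M$ have isotropy group $H$, with Lie algebra $\mathfrak h$, and let $\mathcal N$ be a small ball in the normal space to its orbit. By the slice theorem, $G\times\mathcal N$ is a $G$-equivariant principal $H$-bundle over a tube around the orbit. An invariant connection gives a $(G\times H)$-invariant metric on $G\times\mathcal N$ for which the bundle projection is a Riemannian submersion. Dividing first by $G$, we see that $M/G$ is locally isometric to $(\mathcal N,\tilde g)/H$, for a smooth $H$-invariant metric $\tilde g$.

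Give the normal space the Euclidean structure $\tilde g_0$. Write it as $\RR^j\oplus\mathbb W$, with coordinates $(V,\xi)$, where $\RR^j$ is the fixed space of $H$. There is no nonzero invariant linear form on $\mathbb W$. Hence the two summands are $\tilde g$-orthogonal along $\{\xi=0\}$. After an equivariant linear change of $\xi$ depending smoothly on $V$, the restriction of $\tilde g$ to $\mathbb W$ is Euclidean there. For the same reason as before, the $\RR^j\times\RR^j$ block of $\tilde g$ has no term linear in $\xi$. By Taylor's formula, $\tilde g$ has the form \eqref{eq:metric} at $\xi=\rho\omega$.

A tangent vector to a stratum of the quotient is represented by $(a,b)$ with $b\perp\mathfrak h\omega$. Its squared length is the minimum over $b'\in\mathfrak h\omega$ of
\[
|(a,b+b')|^2_{\tilde g}=|(a,b)|^2_{\tilde g}+2\rho\langle l(a,b),b'\rangle+\langle(1+\rho T)b',b'\rangle .
\]
Here $l$ and $T$ are linear maps into $\mathfrak h\omega$. They are smooth in $(V,\rho)$, with bounds independent of $\omega$, because the subspace $\mathfrak h\omega$ does not depend on $(V,\rho)$. Minimizing subtracts $\rho^2\langle(1+\rho T)^{-1}l,l\rangle$, which preserves the form \eqref{eq:metric}. This proves (E3), with $L$ the quotient of the unit sphere of $\mathbb W$ by $H$. Condition (E1) is immediate, and (E2) follows from the continuity of $\tilde g$.

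For unit vectors $\omega,\omega'\in\mathbb W$, the mean of $\langle\gamma\omega,\omega'\rangle$ over $\gamma\in H$ is zero. Some translate of $\omega$ is therefore within angle $\pi/2$ of $\omega'$, so $M/G$ is narrow. The last assertion follows from the same splitting of the representation.
\end{proof}

\subsection{Harmonic maps into edge spaces}
We use the Sobolev spaces and the energy of \cite{ks}, normalized to agree with the usual energy for smooth targets. Lower semicontinuity, Rellich's theorem for proper targets, and the Sobolev--Poincar\'e inequality hold in this setting \cite{ks,hkst}.

Up to a null set, the domain of a Sobolev map is a countable union of sets on which the map is Lipschitz. The energy density is $n$ times the spherical mean of the squared metric differential \cite[Section 4]{lw}. By (E2), the distance of $X$ induces the metric $g$ on each stratum. Thus $u$ has an approximate differential $\nabla u$ tangent to $S$ at almost every point of $u^{-1}(S)$, and the energy density is $|\nabla u|_g^2$ there. For a map $v$ into a model cone and a positive Lipschitz function $\lambda$,
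\begin{equation}\label{eq:leibniz}
\nabla(\lambda v)=\lambda\nabla v+v\otimes\nabla\lambda .
\end{equation}

We write $s$ for the distance from the center $x$ of the ball under consideration. Put $\Theta(x,r)=r^{2-n}\int_{B_r(x)}|\nabla u|^2$. If $u$ is minimizing, domain variations give the usual monotonicity inequality for small radii $\sigma<r$:
\begin{equation}\label{eq:mono}
\Theta(x,\sigma)+\int_{B_r(x)\setminus B_\sigma(x)}s^{2-n}|\partial_su|^2\leq C\,\Theta(x,r).
\end{equation}

\section{H\"older estimates and splitting}\label{sec:split}
We begin with two metric properties of edge spaces, which take the place of a curvature bound. They lead to a Morrey estimate. We then split the map in a chart and estimate the coupling between its components.

\subsection{Blow-ups of the target}
For sequences of pointed metric spaces, write $(X_i,q_i)\sim(X_i',q_i')$ if the following holds for every $R$. For large $i$ there are bijections, taking $q_i$ to $q_i'$, between sets containing $B_R(q_i)$ and $B_R(q_i')$, and their bi-Lipschitz constants tend to $1$. This is an equivalence relation. We write $X/\delta$ for $X$ with its distance divided by $\delta$.

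\begin{lemma}\label{lem:target}
Let $q_i\in X$ and $\delta_i>0$. Suppose that $X$ is a model cone, or that $X$ is an edge space, the $q_i$ lie in a compact set, and $\delta_i\to0$. Along a subsequence, $(X/\delta_i,q_i)\sim(X',q_i')$ for a fixed model cone $X'$ and a bounded sequence $q_i'$.
\end{lemma}
\begin{proof}
By (E2) at a limit point of $q_i$, it suffices to treat $X=\RR^j\times C(L)$. We use induction on the depth of $L$. After a translation, $q_i=(0,v_i)$. If $|v_i|/\delta_i$ is bounded along a subsequence, a dilation proves the claim.

Otherwise we dilate so that $v_i=\omega_i\in L$ and $\delta_i\to0$, and we may assume $\omega_i\to\omega$. Near $\omega$, the distance of $C(L)$ is asymptotic to that of $\RR\times L$. By (E2) for $L$ at $\omega$, we may replace $X$ by a model cone whose link has smaller depth.
\end{proof}

\begin{lemma}\label{lem:retract}
A model cone is an absolute Lipschitz retract. A compact edge space is bi-Lipschitz to a Lipschitz neighborhood retract in a Euclidean space.
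\end{lemma}
\begin{proof}
By \cite[Lemma 2.3 and Corollary 1.8]{ls}, a complete doubling space is an absolute Lipschitz retract if, for each $m$, every $\delta$-Lipschitz map from $S^m$ has a $C_m\delta$-Lipschitz extension to the unit ball. Suppose doubling or the extension property failed for a model cone along points $q_i$ and scales $\delta_i$. Lemma \ref{lem:target} transfers the failure to unit scale in a bounded part of a fixed model cone. There doubling holds by compactness, and a map $f$ from the sphere extends by $y\mapsto|y|f(y/|y|)$. This is a contradiction.

If $f$ is a bi-Lipschitz embedding of $L$ in a Euclidean space, then $\rho\omega\mapsto\rho(1,f(\omega))$ is one of $C(L)$. Using cutoff functions and induction, we obtain such an embedding $f$ for every compact edge space $X$. By the first part, $f^{-1}$ extends to a Lipschitz map from the Euclidean space to $C(X)$. Near $f(X)$, we compose this extension with the radial projection onto $X$.
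\end{proof}

Embed a model cone isometrically in $\ell^\infty$, and let $\Pi$ be a Lipschitz retraction onto it. Given maps $u_0,u_1$ into the cone and a cutoff function $\eta$, we define their \textbf{interpolation} $u_\eta=\Pi((1-\eta)u_0+\eta u_1)$. It satisfies
\begin{equation}\label{eq:interp}
|\nabla u_\eta|\leq C\bigl(|\nabla u_0|+|\nabla u_1|+d(u_0,u_1)|\nabla\eta|\bigr).
\end{equation}

\subsection{H\"older continuity}
\begin{proposition}\label{prop:holder}
Let $u:\Omega\to X$ be minimizing.
\begin{enumerate}
\item[(a)] Suppose that $X$ is a model cone, or that $X$ is an edge space and $u$ is continuous. Then near each point of $\Omega$ there are $\alpha\in(0,1)$ and $C$ with $\Theta(x,r)\leq Cr^{2\alpha}$. In particular, $u$ is H\"older continuous there.
\item[(b)] If $X$ is a compact edge space, the same holds outside a closed set of zero $\calH^{n-2}$ measure.
\end{enumerate}
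\end{proposition}
\begin{proof}
We first show that, for some $p>2$ and all small balls,
\begin{equation}\label{eq:gehring}
\Bigl(r^{p-n}\int_{B_{r/2}(x)}|\nabla u|^p\Bigr)^{2/p}\leq C\,\Theta(x,r),
\end{equation}
provided in case (b) that $\Theta(x,r)$ is small.

In case (a), compare $u$ with its interpolation with a constant $q\in u(B_r)$. If $u$ is continuous, this is done inside a chart. Hole filling gives
\[
\int_{B_{r/2}}|\nabla u|^2\leq Cr^{-2}\int_{B_r}d^2(u,q).
\]
For continuous $u$, this also shows that $\Theta(x,r)\to0$ locally uniformly.

In case (b), embed $X$ as in Lemma \ref{lem:retract} and use Luckhaus' lemma \cite[Section 2.6]{sim}. For $\kappa\in(0,1)$, it joins two maps $S^{n-1}\to X$, of total energy $a$ and squared $L^2$ distance $b$, across a shell of width $\kappa$. The joining map has energy at most $C(\kappa a+b/\kappa)$, and it is uniformly close to $X$ when $a+b$ is small. Apply this to a constant and the restriction of $u$ to a suitable sphere, and retract onto $X$. If $\Theta(x,r)$ is small in terms of $\kappa$, we get
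\[
\int_{B_{r/2}}|\nabla u|^2\leq C\kappa\int_{B_r}|\nabla u|^2+\frac{C}{\kappa r^2}\inf_q\int_{B_r}d^2(u,q).
\]
By \eqref{eq:mono}, the smallness passes to smaller balls. In both cases, \eqref{eq:gehring} now follows from the Sobolev--Poincar\'e inequality and Gehring's lemma \cite[Chapter V, Proposition 1.1]{gia}.

Next we claim that, locally uniformly in $x$, there is $\theta\in(0,1)$ such that $\Theta(x,\theta r)\leq\frac12\Theta(x,r)$ whenever $r$ and $\Theta(x,r)$ are small. For a model cone, only $r$ is required to be small. Suppose that this fails along $x_i$, $r_i\to0$ and $\theta_i\to0$, and put $\delta_i^2=\Theta(x_i,r_i)$. Unless $X$ is a model cone, we also have $\delta_i\to0$.

By \eqref{eq:mono}, $\Theta(x_i,\sigma)$ is comparable to $\delta_i^2$ for $\theta_ir_i\leq\sigma\leq r_i$. Moreover, for some $\sigma_i\in[\theta_ir_i,r_i/4]$, the annulus $B_{2\sigma_i}\setminus B_{\sigma_i}$ contributes $o(\delta_i^2)$ to the integral in \eqref{eq:mono}. Divide distances by $\sigma_i$ in the domain and by $\delta_i$ in the target. For suitable points $q_i$ in the image,
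\[
\int_{B_1}|\nabla u|^2\geq c,\qquad\int_{B_2}\bigl(|\nabla u|^p+d^2(u,q_i)\bigr)\leq C,\qquad\int_{B_2\setminus B_1}|\partial_su|^2\to0 .
\]
Lemma \ref{lem:target} identifies large balls about $q_i$ with parts of a model cone, in which $q_i$ stays bounded. By the inequalities of Chebyshev and H\"older, the part of $B_2$ not mapped into $\{|\cdot|<R\}$ carries energy at most $\eps_R$ for large $i$, where $\eps_R\to0$ as $R\to\infty$.

Let $\eta$ be a radial cutoff function for $B_1\subset B_2$. Let $\chi$ decrease linearly from $1$ on $[0,R]$ to $0$ on $[2R,\infty)$. On $\{|u|<2R\}$, replace $u$ by $(1-t\eta\chi(|u|))u$, where $0<t<1$. By minimality and \eqref{eq:leibniz},
\[
0\leq-t(c-\eps_R)+Ct\eps_R+Ct^2R^2+o(1)\qquad\text{as }i\to\infty .
\]
The cross term containing $\nabla\eta$ is part of the $o(1)$, because it involves only $\partial_su$. Choosing $R$ large and then $t$ small gives a contradiction.

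Iterating the claim proves (a). In case (b), it proves the estimate near every point with $\liminf_{r\to0}\Theta(x,r)=0$. The other points form a closed set, which has zero $\calH^{n-2}$ measure because $|\nabla u|^2$ is locally integrable.
\end{proof}

\subsection{Local splitting and metric estimates}\label{sec:setting}
The following setting is used from here through Theorem \ref{thm:local}, and in the Appendix. Let $U\subset\Omega$ be a small ball. On a neighborhood of $\overline U$, the map $u$ minimizes energy, satisfies $\Theta(x,r)\leq Cr^{2\alpha}$, and takes values in a chart with cone $Y=C(L)$. We write
\[
u=(V,v),\qquad Z=\{x\in U:v(x)=O\}.
\]
We allow $X=Y$, with the identity chart and $j=0$. Constants may depend on $u$, $U$ and the chart, and all radii are at most a small $r_0$.

The bound on $\Theta$ and Morrey's lemma \cite[Lemma 5.4.1]{mor} give
\begin{equation}\label{eq:hardy}
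\int_{B_r}f^2|\nabla V|^2\leq Cr^{2\alpha}\int_{B_r}\bigl(|\nabla f|^2+r^{-2}f^2\bigr),\qquad f\in W^{1,2}(B_r).
\end{equation}
Put $\calM(v)=\int_{B_r(x)}(|\nabla v|^2+r^{-2}|v|^2)$.

\begin{lemma}\label{lem:almost}
If $x\in Z$ and $\tilde v\in W^{1,2}(B_r(x),Y)$ has the same trace as $v$, then
\[
\int_{B_r(x)}|\nabla v|^2\leq\int_{B_r(x)}|\nabla\tilde v|^2+Cr^\alpha\bigl(\calM(v)+\calM(\tilde v)\bigr).
\]
\end{lemma}
\begin{proof}
On $B_r(x)$ we have $|v|\leq Cr^\alpha$. After a radial projection we may assume $|\tilde v|\leq\sup_{B_r(x)}|v|$. By \eqref{eq:metric}, the term $K$ in the energy density of $u$ satisfies
\[
|K|\leq Cr^\alpha|\nabla v|^2+Cr^{-\alpha}|v|^2|\nabla V|^2 .
\]
Its integral is at most $Cr^\alpha\calM(v)$ by \eqref{eq:hardy}. The same holds for $\tilde v$. Now compare $u$ with $(V,\tilde v)$.
\end{proof}

\section{Smoothed order for the singular component}\label{sec:order}
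In this section we prove a dichotomy. At a point of $Z$, either the frequency of $v$ is bounded and almost monotone, or $v$ decays exponentially. We use only Lemma \ref{lem:almost}.

Let $\phi$ equal $1$ on $[0,\frac12]$, decrease linearly on $[\frac12,1]$, and vanish on $[1,\infty)$. Given $x\in Z$, put $\xi=s\partial_s$ and $dm_r=2s^{-1}\mathbf 1_{\{r/2<s<r\}}\,d\mathrm{vol}$. The smoothed energy and height are
\[
E(x,r)=\int\phi(s/r)|\nabla v|^2,\qquad I(x,r)=\int|v|^2\,dm_r .
\]
When $I>0$, we set
\[
N=\frac{rE}{I},\qquad Q=\frac1I\int|\nabla_\xi v-Nv|^2\,dm_r .
\]
Let $\beta=\alpha/2$. Primes denote derivatives in $r$.

\begin{lemma}\label{lem:var}
For $x\in Z$ and almost every $r$, with $\calM=\calM(v)$,
\begin{align}
rE&=\int\langle v,\nabla_\xi v\rangle\,dm_r+O(r^{1+\beta}\calM),\label{eq:outer}\\
r^2E'&=(n-2)rE+2\int|\nabla_\xi v|^2\,dm_r+O(r^{1+\beta}\calM),\label{eq:inner}\\
rI'&=(n-1)I+2\int\langle v,\nabla_\xi v\rangle\,dm_r+O(r^2I),\label{eq:height}\\
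\calM&\leq C(E+rE'+I/r).\label{eq:M}
\end{align}
\end{lemma}
\begin{proof}
Consider the variation $(1+t\phi(s/r))v$. Consider also the domain variation generated by a smooth vector field, compactly supported in $B_r(x)$, whose derivative is bounded by a fixed constant. In each case the energy changes by $t$ times the first variation, plus $O(t^2\calM)$. Lemma \ref{lem:almost} with $t=\pm r^\beta$ shows that the first variation is $O(r^\beta\calM)$.

The first variation gives \eqref{eq:outer}. Since $r^2E'=\int s^2|\nabla v|^2\,dm_r$, the second gives \eqref{eq:inner} when the vector field approximates $\phi(s/r)\xi$. Identity \eqref{eq:height} follows by differentiation in polar coordinates. Finally, $\int_{B_r}|\nabla v|^2\leq E+rE'$, and the Poincar\'e inequality for $|v|$ gives \eqref{eq:M}.
\end{proof}

\begin{lemma}\label{lem:ode}
For almost every $r$ with $I>0$ and $r^\beta(1+N)\leq c$,
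\[
rN'\geq Q-Cr^\beta(1+N)^3,\qquad\bigl|r(\log r^{1-n}I)'-2N\bigr|\leq Cr^\beta(1+N^2+Q).
\]
\end{lemma}
\begin{proof}
Put $b=I^{-1}\int\langle v,\nabla_\xi v\rangle\,dm_r$ and $a=I^{-1}\int|\nabla_\xi v|^2\,dm_r$. Then $Q=a-2Nb+N^2$ and $a\leq2Q+2N^2$. Substituting \eqref{eq:inner} in \eqref{eq:M} and absorbing the error gives $r\calM/I\leq C(1+N^2+Q)$. By \eqref{eq:outer},
\[
|N-b|\leq Cr^\beta(1+N^2+Q).
\]
Together with \eqref{eq:height}, this proves the second estimate. Also,
\[
rN'=2a-2Nb+O\bigl(r^\beta(1+N^2+Q)\bigr),\qquad a-Nb=Q+N(b-N).
\]
Thus $rN'\geq2Q-Cr^\beta(1+N)(1+N^2+Q)$, and the first estimate follows.
\end{proof}

\begin{definition}
A point $x\in Z$ has \textbf{finite order} if $I(x,r)>r^{1+\beta/4}E(x,r)$ for some $r\leq r_0$. This is a relatively open condition in $Z$.
\end{definition}

\begin{lemma}\label{lem:dichotomy}
Let $x_0\in Z$.
\begin{enumerate}
\item[(a)] If $x_0$ has finite order, there are $A_0,\Lambda,r_1>0$ such that the following holds for $x\in Z$ near $x_0$ and $r\leq r_1$. We have $I(x,r)>0$, and the \textbf{smoothed order} $\Ord(x,r)=N(x,r)+A_0r^\beta$ satisfies
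\begin{gather}
\alpha\leq\Ord\leq\Lambda,\qquad r\Ord'\geq Q+r^\beta,\label{eq:ord}\\
\log\frac{r^{1-n}I(x,r)}{\sigma^{1-n}I(x,\sigma)}=2\int_\sigma^r\Ord(x,t)\frac{dt}{t}+O(r^\beta),\qquad\sigma<r.\label{eq:logI}
\end{gather}
\item[(b)] Otherwise, $\int_{B_r(x_0)}(|\nabla v|^2+|v|^2)\leq C\exp(-cr^{-\beta/4})$ for small $r$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) There is $r_1\leq r_0$ with $N(x,r_1)<r_1^{-\beta/4}$ for $x\in Z$ near $x_0$. Consider the maximal interval $(\sigma,r_1]$ on which $I>0$ and $N<r_1^{-\beta/4}+1$. Lemma \ref{lem:ode} applies there, and the error in its first estimate integrates to at most $Cr_1^{\beta/4}<\frac12$. Hence $N\leq r_1^{-\beta/4}+\frac12$ on this interval, and $\int Q\,dr/r\leq C$. If $\sigma>0$, the second estimate shows that $I(x,\sigma)>0$, contradicting maximality. So $\sigma=0$.

For large $A_0$ we obtain \eqref{eq:ord} and \eqref{eq:logI}, except for the bound $\Ord\geq\alpha$. That bound follows from \eqref{eq:logI} and monotonicity, since $r^{1-n}I\leq Cr^{2\alpha}$.

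(b) Here $I\leq r^{1+\beta/4}E$ for all $r\leq r_0$. By \eqref{eq:outer}, \eqref{eq:M} and the Cauchy--Schwarz inequality,
\[
E\leq(r^{\beta/4}E\cdot rE')^{1/2}+Cr^\beta(E+rE').
\]
Thus $E\leq Cr^{1+\beta/4}E'$. Integrating gives the stated decay for $E$, and hence for $I$. The Poincar\'e inequality finishes the proof.
\end{proof}

In case (a), summing over dyadic annuli gives, for $t\leq1$ and small $r$,
\begin{equation}\label{eq:doubling}
ct^{n+2\Lambda}\leq\frac{\int_{B_{tr}(x)}|v|^2}{\int_{B_r(x)}|v|^2}\leq Ct^{n+2\alpha},\qquad r^2\int_{B_r(x)}|\nabla v|^2\leq C\int_{B_r(x)}|v|^2 .
\end{equation}

\section{Unique continuation}\label{sec:uc}
We now show that case (b) of Lemma \ref{lem:dichotomy} occurs only when $v\equiv O$. We first compare $V$ with a smooth harmonic map. Next we derive variation formulae whose errors are small at high frequency. Finally we prove and iterate a three-ball inequality.

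Fix $x\in Z$ and write $B_r=B_r(x)$. The image $V(B_r)$ lies in a geodesic ball of $h$ of radius $Cr^\alpha$. By \cite{hkw}, there is a finite-energy harmonic map $w$ from $B_r$ into that ball which has the trace of $V$ and is smooth in the interior. The Caccioppoli inequality and the small-energy estimate \cite{sch} give
\begin{equation}\label{eq:w}
\delta|\nabla w|+\delta^2|\nabla^2w|\leq Cr^\alpha\qquad\text{at distance }\delta\text{ from }\partial B_r .
\end{equation}
Put $\zeta=V-w$. We have the exact expansion
\begin{equation}\label{eq:expand}
\begin{split}
h_V(\nabla V,\nabla V)={}&h_w(\nabla w,\nabla w)+\bigl[2h_w(\nabla w,\nabla\zeta)+(Dh_w\zeta)(\nabla w,\nabla w)\bigr]\\
&+h_V(\nabla\zeta,\nabla\zeta)+2(h_V-h_w)(\nabla w,\nabla\zeta)\\
&+(h_V-h_w-Dh_w\zeta)(\nabla w,\nabla w).
\end{split}
\end{equation}
The bracket is linear in $\zeta$. Since $w$ is harmonic, its integral vanishes for every bounded $\zeta\in W_0^{1,2}$.

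\begin{lemma}\label{lem:superlinear}
With $\mu=\sup_{B_r}|v|$, we have $\int_{B_r}|\nabla\zeta|^2\leq C\mu\,\calM(v)$.
\end{lemma}
\begin{proof}
We have $|\zeta|\leq Cr^\alpha$ and $|\nabla w|\leq|\nabla V|+|\nabla\zeta|$. So \eqref{eq:hardy} and the Poincar\'e inequality give
\[
\int|\zeta|^2\bigl(|\nabla V|^2+|\nabla w|^2\bigr)\leq Cr^{2\alpha}\int|\nabla\zeta|^2 .
\]
By \eqref{eq:expand}, the $h$-energy of $V$ exceeds that of $w$ by at least $c\int|\nabla\zeta|^2$. On the other hand, (E3) shows that the terms $K$ for $(V,v)$ and for $(w,v)$ differ by at most
\begin{align*}
&C|v|\,|\nabla\zeta|\bigl(|v||\nabla V|+|v||\nabla\zeta|+|\nabla v|\bigr)+C|\zeta|\,|v|\bigl(|v||\nabla V|^2+|\nabla V||\nabla v|+|\nabla v|^2\bigr)\\
&\qquad\leq C\mu\bigl(|\nabla\zeta|^2+(|\zeta|^2+|v|^2)|\nabla V|^2+|\nabla v|^2\bigr).
\end{align*}
Compare $u$ with $(w,v)$, apply \eqref{eq:hardy}, and absorb the terms in $\zeta$ using $\mu\leq Cr^\alpha$.
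\end{proof}

Rescale the domain so that $B_r$ has radius one. Put $z=(\zeta,v)$, and measure $z$ and $\nabla z$ with $h_w$ on the first factor. For $\tau\geq1$ let $e_\tau=|\nabla z|^2+\tau^2|z|^2$. Define the following functions of $t=\log s$:
\begin{gather*}
D=s^{2-n}\int_{B_s}|\nabla z|^2,\qquad J=\int_{B_s}e_\tau,\\
f_0=s^{1-n}\int_{\partial B_s}|z|^2,\qquad f_1=s^{2-n}\int_{\partial B_s}\langle z,\partial_sz\rangle,\qquad f_2=s^{3-n}\int_{\partial B_s}|\partial_sz|^2 .
\end{gather*}
Then $f_1^2\leq f_0f_2$. For these functions, primes denote derivatives in $t$.

\begin{lemma}\label{lem:zvar}
Let $\theta$ be small and $s_1<1$. Suppose that on $B_{s_1}$
\begin{equation}\label{eq:small}
|z|\leq\theta,\qquad r^2+|\nabla w|\leq\theta\tau,\qquad|\nabla^2w|\leq\theta\tau^2 .
\end{equation}
Then for almost every $t\in(-3,\log s_1)$,
\[
|D'-2f_2|+\tau|D-f_1|+\tau|f_0'-2f_1|\leq C\theta(J'+\tau J).
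\]
\end{lemma}
\begin{proof}
The integral of the first line of \eqref{eq:expand} is unchanged by compactly supported variations of $\zeta$. Hence $z$ minimizes the integral of
\[
F(y,z,\nabla z)=|\nabla z|^2+R(y,z,\nabla z),
\]
where $R$ is the sum of $K$, of $(h_V-h_w)(\nabla\zeta,\nabla\zeta)$, and of the last two terms of \eqref{eq:expand}. Here $V=w(y)+\zeta$. We use normal coordinates $y$, in which the first derivatives of the domain metric are $O(r^2)$. Applying (E3) and \eqref{eq:small} to each term, we find
\[
|R|+\bigl|\partial_\lambda R(y,\lambda z,\nabla z)\big|_{\lambda=1}\bigr|+e_\tau^{1/2}|\partial_{\nabla z}R|+\tau^{-1}|\partial_yF|\leq C\theta e_\tau .
\]

Consider a domain variation of $z$, with $w$ kept fixed. After the change of variables, only $y$ and $\nabla z$ are differentiated in $F$. Take the vector field $\eta\xi$, where $\eta$ is radial and tends to the indicator function of $B_s$. This gives
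\[
s\int_{\partial B_s}\bigl(|\nabla z|^2-2|\partial_sz|^2\bigr)-(n-2)\int_{B_s}|\nabla z|^2=O(\theta J'+\theta\tau J).
\]
The variation $(1+\lambda\eta)z$, with the same $\eta$, gives
\[
\int_{B_s}|\nabla z|^2-\int_{\partial B_s}\langle z,\partial_sz\rangle=O(\theta J+\theta\tau^{-1}J').
\]
Finally, differentiating $h_w$ and the volume form gives $|f_0'-2f_1|\leq C\theta\tau f_0$, and $\tau^2f_0\leq CJ'$.
\end{proof}

In the original scale, let $\calE(r)=\int_{B_r(x)}(|\nabla v|^2+|v|^2)$. Put $\gamma=\alpha/(2\alpha+n)$, and fix $\eps\in(0,\beta/4)$ with $(1+\eps)^2\leq1+\gamma$.

\begin{lemma}\label{lem:three}
Suppose that $x$ does not have finite order and that $\calE(r)>0$ for all $r>0$. If $\ell$ is sufficiently large, $\ell^{-1}\leq d\leq1$, and
\[
\calE(r)\leq e^{-\ell},\qquad\calE(e^{-d}r)\geq e^{-(1+\eps)\ell},
\]
then $\calE(e^{-(2+\eps/2)d}r)>e^{-(1+\eps)^2\ell}$.
\end{lemma}
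\begin{proof}
Assume that the conclusion fails. We write $\lesssim$ for inequalities up to a factor $\ell^C$.

\emph{Step 1: the size of $z$.} Since $\calE>0$, we have $r\to0$ as $\ell\to\infty$. Lemma \ref{lem:dichotomy}(b) gives $r\geq\ell^{-C}$, so rescaling costs only powers of $\ell$. H\"older continuity gives $\mu^{2+n/\alpha}\leq C\calE(r)$, that is, $\mu\leq Ce^{-\gamma\ell}$. By Lemma \ref{lem:superlinear},
\[
\int(|\nabla\zeta|^2+|\zeta|^2)\lesssim e^{-(1+\gamma)\ell}.
\]
Take $\tau=\eps\ell/d$, so that $1\leq\tau\leq\ell^2$. Then
\begin{equation}\label{eq:J}
J(0)\lesssim e^{-\ell},\qquad J(-d)\gtrsim e^{-(1+\eps)\ell},\qquad J(-(2+\tfrac\eps2)d)\lesssim e^{-(1+\eps)^2\ell}.
\end{equation}
Let $\kappa=\eps/100$ and $s_1=e^{-\kappa d}$. By \eqref{eq:w}, the $C^\alpha$ norm of $|z|$ on $B_{s_1}$ is at most $\ell^C$. Interpolating with \eqref{eq:J} gives $|z|\lesssim e^{-\gamma\ell}$ there. Hence \eqref{eq:small} holds with $\theta=C(r^\alpha+\ell^{-1})/\ell$. In particular, $\theta\ell\to0$.

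\emph{Step 2: the weight.} Put $\Psi(\sigma)=(1+\eps/8)\sigma+\eps\sigma^2/48$. On $[0,3]$ its slope lies between $1+\eps/8$ and $1+\eps/4$. Therefore
\begin{equation}\label{eq:Psi}
\Psi(1)-\Psi(2\kappa)>1,\qquad\Psi(2+\tfrac\eps2+\kappa)-\Psi(1)<1+\eps .
\end{equation}
Let $\psi(t)=\eps\ell\,\Psi(-t/d)$. On $[-3d,0]$ we have $\tau\leq-\psi'\leq2\tau$ and $\psi''=\tau^2/(24\ell)$. Choose a cutoff function $\chi(t)$ which equals $1$ on $[-(2+\frac\eps2)d,-2\kappa d]$, is supported within distance $\kappa d$ of this interval, and has $|\chi'|\leq C/d$. Set
\[
T_0=\int\chi e^\psi J'\,dt,\qquad T_1=\tau^2\int\chi e^\psi f_0\,dt,\qquad T_2=\int|\chi'|e^\psi(J+J')\,dt .
\]

\emph{Step 3: the weighted estimate.} Integration by parts gives $\tau\int\chi e^\psi J\leq T_0+T_2$. By Lemma \ref{lem:zvar},
\[
e^{-\psi}\bigl(e^\psi(2D+\psi'f_0)\bigr)'\geq\bigl(4f_2+4\psi'f_1+\psi'^2f_0\bigr)+\psi''f_0-C\theta(J'+\tau J).
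\]
The expression in parentheses on the right is nonnegative, since $f_1^2\leq f_0f_2$. Multiplying by $\chi e^\psi$ and integrating yields
\begin{equation}\label{eq:T1}
T_1\leq C\theta\ell\,T_0+C\ell\,T_2 .
\end{equation}
Next, $J'\leq(s^{n-2}D)'+C\tau^2f_0$. Integrate the first term by parts, and use Lemma \ref{lem:zvar} to replace $D$ by $f_1$. Since $f_2\leq CJ'$, we obtain
\[
T_0\leq CT_1+T_2+C\tau\int\chi e^\psi D\leq CT_1+CT_2+C(T_0T_1)^{1/2}+C\theta T_0 .
\]
Thus $T_0\leq C(T_1+T_2)$. As $\theta\ell\to0$, \eqref{eq:T1} now gives $T_0\leq C\ell\,T_2$.

\emph{Step 4: conclusion.} Bound $T_0$ below by the integral over $[-(2+\frac\eps2)d,-d]$, and use \eqref{eq:J} on both sides. We get
\[
e^{\ell(\eps\Psi(1)-1-\eps)}\lesssim e^{\ell(\eps\Psi(2\kappa)-1)}+e^{\ell(\eps\Psi(2+\eps/2+\kappa)-(1+\eps)^2)} .
\]
For large $\ell$ this contradicts \eqref{eq:Psi}.
\end{proof}

\begin{theorem}\label{thm:uc}
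Either $v\equiv O$ on $U$, or every point of $Z$ has finite order.
\end{theorem}
\begin{proof}
Suppose that $x\in Z$ does not have finite order and that $\calE(r)>0$ for all $r>0$. Let $\ell_i=(1+\eps)^i$. For large $i$, choose $r_i$ with $\calE(r_i)=e^{-\ell_i}$, and put $d_i=\log(r_i/r_{i+1})$. Since $r_i\to0$, we have $\sum d_i=\infty$. Hence $d_i\geq\ell_i^{-1}$ for arbitrarily large $i$.

For such an $i$, apply Lemma \ref{lem:three} with $\ell=\ell_i$, $d=\min\{d_i,1\}$ and $r=e^dr_{i+1}$. It gives
\[
d_{i+1}\geq(1+\eps/2)\min\{d_i,1\}.
\]
In particular $d_{i+1}\geq\ell_{i+1}^{-1}$, so the argument repeats, and $d_i\geq1$ for all large $i$. It follows that $r_i\leq Ce^{-i}$ and $\ell_i\leq e^{\eps i}\leq Cr_i^{-\eps}$. But Lemma \ref{lem:dichotomy}(b) gives $\ell_i\geq cr_i^{-\beta/4}-C$, and $\eps<\beta/4$. This is a contradiction.

Thus a point of $Z$ which does not have finite order is an interior point of $Z$. The converse follows from Lemma \ref{lem:dichotomy}(a). Since finite order is an open condition, the interior of $Z$ is closed in $U$. It is therefore empty or equal to $U$.
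\end{proof}

\section{Homogeneity and pinching}\label{sec:hom}
This section shows that small pinching makes $v$ nearly homogeneous. We also bound the number of translation symmetries of the limiting maps, which is the only step that uses narrowness.

Assume from now on that $v\not\equiv O$. Let $k=n-2$ if any two points of $L$ are joined by a path of length less than $\pi$, and let $k=n-1$ otherwise. Fix $x_0\in Z$ and a small compact neighborhood $Z_0$ of $x_0$ in $Z$ on which Lemma \ref{lem:dichotomy}(a) holds. We work in normal coordinates at $x_0$, and $\BB_r$ denotes a coordinate ball.

For $x\in Z_0$ define the \textbf{averaged order} and the \textbf{pinching} by
\[
\Phi(x,r)=\frac1r\int_0^r\Ord(x,t)\,dt,\qquad W(x,r)=\Ord(x,r)-\Phi(x,r).
\]
Then $\Phi$ is nondecreasing in $r$, $0\leq W\leq\Lambda$, and $W(x,r)\to0$ as $r\to0$. By \eqref{eq:ord}, and since $rW$ is nondecreasing,
\begin{equation}\label{eq:W}
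W=r\Phi'=\frac1r\int_0^rt\Ord'\,dt\geq cr^\beta,\qquad W(x,r)\leq2\bigl(\Phi(x,2r)-\Phi(x,r)\bigr).
\end{equation}

\begin{lemma}\label{lem:pinch}
If $x,y\in Z_0$ and $|x-y|<r$, then
\[
\int_{\BB_{2r}(x)}\bigl|\nabla_{p-y}v(p)-\Ord(y,8r)v(p)\bigr|^2\,dp\leq CW(y,8r)\int_{\BB_{2r}(x)}|v|^2 .
\]
\end{lemma}
\begin{proof}
Let $R=8r$, and center all quantities at $y$. By Fubini's theorem,
\[
\int_{B_{R/2}(y)}|\nabla_\xi v-\Ord(R)v|^2\leq\int_0^RI(t)\bigl(Q(t)+(\Ord(R)-N(t))^2\bigr)\,dt .
\]
Here $I(t)\leq CI(R)$ and $Q\leq t\Ord'$. Also,
\[
(\Ord(R)-N(t))^2\leq\Lambda\bigl(\Ord(R)-\Ord(t)+A_0t^\beta\bigr).
\]
By \eqref{eq:W}, the right side of the first display is at most $CRI(R)W(R)$. Now $\BB_{2r}(x)\subset B_{R/2}(y)$ and $\xi(p)=p-y+O(r^2)$. The lemma follows from \eqref{eq:doubling} and $W\geq cr^\beta$.
\end{proof}

Let $\calF$ be the set of $1$-Lipschitz functions $f:Y\to\RR$ with $f(\lambda v)=\lambda f(v)$. It contains $|v|$ and the functions $\lim_{R\to\infty}(R-d(R\omega,v))$ for $\omega\in L$. Hence it separates the points of $Y$.

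Given $x_i\in Z_0$ and $r_i\to0$, define the \textbf{blow-up maps} $v_i(p)=\lambda_iv(x_i+r_ip)$, with $\lambda_i$ chosen so that $\int_{\BB_2}|v_i|^2=1$.

\begin{lemma}\label{lem:blowup}
A subsequence of $v_i$ converges in $L^2(\BB_2)$ to a map $v_\infty\not\equiv O$. This map minimizes energy for a constant metric on $\BB_2$, and $\int_{\BB_t}|v_\infty|^2\leq Ct^{n+2\alpha}$.

Suppose in addition that $\xi_i\to\xi_\infty$ are affine vector fields, that $a_i\to a$ are constants, and that $\|\nabla_{\xi_i}v_i-a_iv_i\|_{L^2(\BB_2)}\to0$. Then
\begin{equation}\label{eq:limit}
\nabla_{\xi_\infty}(f\circ v_\infty)=a\,f\circ v_\infty\qquad\text{for all }f\in\calF .
\end{equation}
\end{lemma}
\begin{proof}
Convergence and the decay estimate follow from \eqref{eq:doubling} and Rellich's theorem.

Let $\tilde v$ agree with $v_\infty$ outside $\BB_t$, where $t<2$, and let $\delta>0$. Along a subsequence, some annulus $\BB_{t''}\setminus\BB_{t'}$ with $t<t'<t''<2$ carries energy at most $\delta$ for both $v_i$ and $v_\infty$. Interpolate between $v_\infty$ and $v_i$ on this annulus. Then \eqref{eq:interp} and Lemma \ref{lem:almost} give
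\[
\int_{\BB_{t'}}|\nabla v_i|^2\leq\int_{\BB_{t'}}|\nabla\tilde v|^2+C\delta+o(1).
\]
Minimality follows by lower semicontinuity.

For $f\in\calF$ and smooth $\lambda>0$, we have $|\nabla_{\xi_i}(\lambda f\circ v_i)|\leq|\nabla_{\xi_i}(\lambda v_i)|$ almost everywhere. Let $\log\lambda$ range over a countable dense set of linear functions. By \eqref{eq:leibniz}, we obtain
\[
|\nabla_{\xi_i}(f\circ v_i)-a_if\circ v_i|\leq|\nabla_{\xi_i}v_i-a_iv_i| .
\]
Passing to the weak limit gives \eqref{eq:limit}.
\end{proof}

Suppose that $y_i\in Z_0\cap\BB_{r_i}(x_i)$ and $W(y_i,8r_i)\to0$. By Lemmas \ref{lem:pinch} and \ref{lem:blowup}, along a subsequence, $v_\infty$ is homogeneous about $\lim(y_i-x_i)/r_i$. Its degree is $\lim\Ord(y_i,8r_i)\geq\alpha$. We extend it homogeneously to $\RR^n$. By scaling, the extension minimizes energy on every ball.

\begin{lemma}\label{lem:symmetry}
Let $v_\infty$ be such a homogeneous limit. If \eqref{eq:limit} holds for a constant vector $\xi_\infty$, then $a=0$ and $v_\infty$ is invariant along $\xi_\infty$. The space of such vectors has dimension at most $k$.
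\end{lemma}
\begin{proof}
The two sides of \eqref{eq:limit} are homogeneous of different degrees, so both vanish. Taking $f=|\cdot|$ gives $a=0$, and invariance follows because $\calF$ separates points. A constant map which is homogeneous of positive degree equals $O$. Hence the dimension is at most $n-1$.

Suppose that it equals $n-1$. In orthonormal coordinates, $v_\infty(p)=\gamma_0(p_1)$ with $\gamma_0(0)=O$. We claim that $\gamma_0$ minimizes energy on $[-1,1]$. Otherwise, use a better curve over a ball of radius $R$ in the remaining variables, and interpolate in a shell of width one. This saves energy $cR^{n-1}$ at a cost of $CR^{n-2}$, which is impossible for large $R$.

So $\gamma_0$ is a nonconstant shortest path, made of two radial segments meeting at $O$. If their directions were joined in $L$ by a path of length less than $\pi$, the cone over that path would contain a shorter curve. Thus this case cannot occur when $k=n-2$.
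\end{proof}

\section{Mean Flatness}\label{sec:flat}
We now bound the distance from $Z_0$ to a $k$-plane by the pinching. We then show that the order is nearly constant on $Z_0$ wherever the pinched points span a $k$-plane. These are the two facts needed in the Appendix.

\begin{definition}
The \textbf{$k$-th mean flatness} of a Radon measure $\nu$ is
\[
D^k_\nu(x,r)=\inf_P\,r^{-k-2}\int_{\BB_r(x)}\dist^2(y,P)\,d\nu(y),
\]
where $P$ ranges over affine $k$-planes.
\end{definition}

\begin{proposition}\label{prop:flat}
For $x\in Z_0$ and small $r$, there is a $k$-plane $P$ through $x$ such that
\[
\dist^2(y,P)\leq Cr^2\bigl(W(x,8r)+W(y,8r)\bigr)\qquad\text{for all }y\in Z_0\cap\BB_r(x).
\]
Consequently, for every Radon measure $\nu$ on $Z_0$,
\begin{equation}\label{eq:flat}
D_\nu^k(x,r)\leq\frac{C}{r^k}\int_{\BB_r(x)\setminus\{x\}}\bigl(W(x,8r)+W(y,8r)\bigr)\,d\nu(y).
\end{equation}
\end{proposition}
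\begin{proof}
On $\RR^n\times\RR$ consider the quadratic form
\[
\mathcal Q(b,a)=\int_{\BB_{2r}(x)}|r\nabla_bv-av|^2\Big/\int_{\BB_{2r}(x)}|v|^2 .
\]
We claim that there is $\delta_0>0$ such that, if $W(x,8r)\leq\delta_0$, then $\mathcal Q$ has at most $k$ eigenvalues less than $\delta_0$. Otherwise there are $x_i,r_i$ for which $W(x_i,8r_i)$ and $k+1$ eigenvalues tend to zero. By \eqref{eq:W}, $r_i\to0$. The blow-up limit is homogeneous, and it satisfies \eqref{eq:limit} for $k+1$ orthonormal pairs $(\xi_\infty,a)$. This contradicts Lemma \ref{lem:symmetry}.

If $W(x,8r)>\delta_0$, any $k$-plane through $x$ will do. Otherwise, apply Lemma \ref{lem:pinch} with centers $x$ and $y$ and subtract. The vector
\[
\Bigl(\frac{y-x}{r},\ \Ord(x,8r)-\Ord(y,8r)\Bigr)
\]
has $\mathcal Q\leq C(W(x,8r)+W(y,8r))$. By the claim, the same bound holds for its squared distance from the span of the first $k$ eigenvectors. Project this span to $\RR^n$, translate it to $x$, and take a $k$-plane $P$ containing it.
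\end{proof}

\begin{corollary}\label{cor:nodisc}
The set $Z_0$ contains no flat disc of dimension $k+1$.
\end{corollary}
\begin{proof}
Let $\Delta$ be such a disc, and let $x$ lie in the concentric disc of half the radius. For small $r$ and any $k$-plane $P$, the mean of $\dist^2(\cdot,P)$ over $\Delta\cap\BB_r(x)$ is at least $cr^2$. Applying Proposition \ref{prop:flat} and integrating in $x$ gives $c\leq\int_\Delta W(y,8r)\,d\calH^{k+1}(y)$. The right side tends to zero by dominated convergence.
\end{proof}

Points $y_0,\dots,y_k$ \textbf{$\sigma$-effectively span} a $k$-plane if each $y_m$, $m\geq1$, has distance at least $\sigma$ from the affine span of the preceding ones.

\begin{lemma}\label{lem:span}
For $\tau,\delta>0$ there is $\delta'>0$ with the following property. Suppose that $x\in Z_0$, that $y_0,\dots,y_k\in Z_0\cap\BB_r(x)$ $\tau r$-effectively span a $k$-plane, and that $W(y_m,8r)\leq\delta'$ for all $m$. Then
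\[
\Phi(x,r/5)\geq\Ord(y_0,8r)-\delta .
\]
\end{lemma}
\begin{proof}
Take counterexamples with $\delta'\to0$, so that $r_i\to0$, and blow up at $x_i$. The limit $v_\infty$ is homogeneous about $k+1$ points spanning a $k$-plane $P$. Subtract the corresponding equations \eqref{eq:limit} and use Lemma \ref{lem:symmetry}. We find that the degrees have a common value $a$ and that $v_\infty$ is invariant along $P$.

By Proposition \ref{prop:holder}(a), $v_\infty$ is continuous and falls under the setting of Section \ref{sec:setting}, with $X=Y$. The decay estimate in Lemma \ref{lem:blowup} gives $v_\infty(0)=O$. If $0\notin P$, then $v_\infty=O$ on a half-plane of dimension $k+1$. This contradicts Theorem \ref{thm:uc} and Corollary \ref{cor:nodisc}, applied to $v_\infty$. So $0\in P$, and $v_\infty$ is homogeneous of degree $a$ about $0$.

By $L^2$ convergence and \eqref{eq:logI},
\[
\int_{t'}^t\Ord(x_i,\sigma r_i)\,\frac{d\sigma}{\sigma}\to a\log\frac{t}{t'}\qquad\text{for }0<t'<t<1 .
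\]
Monotonicity gives $\Ord(x_i,tr_i)\to a$ for each $t\in(0,1)$. Hence $\Phi(x_i,r_i/5)\to a$. Since $a$ is also the limit of $\Ord(y_0,8r)$ along the sequence, this is a contradiction.
\end{proof}

\section{Main Results}\label{sec:main}
\subsection{Local Results}
The local theorem combines the flatness estimate with the covering result in the Appendix. We use the following criterion of Azzam and Tolsa \cite[Corollary 1.3]{at}. Let $A\subset\RR^n$ be a Borel set with $\calH^k(A)<\infty$, and let $\nu$ be the restriction of $\calH^k$ to $A$. If $\int_0^1D^k_\nu(x,r)\,dr/r<\infty$ for $\nu$-almost every $x$, then $A$ is $k$-rectifiable.

\begin{theorem}\label{thm:local}
In the setting of Section \ref{sec:setting}, suppose that $v\not\equiv O$. Then every point of $Z$ has a neighborhood $Z_0$ in $Z$ which is $k$-rectifiable and satisfies $|B_\varrho(Z_0)|\leq C\varrho^{n-k}$ for small $\varrho$.
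\end{theorem}
\begin{proof}
Apply Proposition \ref{prop:cover} to maximal $\varrho$-separated subsets. This gives the volume bound. It also shows that the restriction $\nu$ of $\calH^k$ to $Z_0$ satisfies $\nu(\BB_r(p))\leq Cr^k$. If $k=0$, then $Z_0$ is finite. If $k\geq1$, then \eqref{eq:flat}, Fubini's theorem and \eqref{eq:W} give, for small $R$,
\[
\int\!\!\int_0^RD^k_\nu(x,r)\,\frac{dr}{r}\,d\nu(x)\leq C\int\!\!\int_0^RW(y,8r)\,\frac{dr}{r}\,d\nu(y)\leq C\Lambda\,\nu(Z_0)<\infty .
\]
The criterion above applies.
\end{proof}

\subsection{Proof of the Main Theorems}
\begin{proof}[Proof of Theorem \ref{thm:edge}]
Proposition \ref{prop:holder} gives $\calH^{n-2}(\Omega\setminus\Omega_c)=0$. It also places a neighborhood $U$ of each $x\in\Omega_c$ in the setting of Section \ref{sec:setting}, with the chart at $u(x)$. If $S$ is the stratum of $u(x)$, then $Z=U\cap u^{-1}(S)$.

When $x\in\calS(u)$ we have $v\not\equiv O$, so Theorem \ref{thm:local} applies. The integer $k$ in that theorem is at most the one in Theorem \ref{thm:edge}. A finite cover of $A$ proves (ii). There are countably many strata, so a countable cover proves (i).

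Near $x$, the function $\dist(u,S)$ is comparable to $|v|$. Under the hypothesis of (iii), the point $x$ cannot have finite order, by \eqref{eq:doubling}. So $v\equiv O$ on $U$ by Theorem \ref{thm:uc}. If $S$ is closed, the same theorem shows that the interior of $u^{-1}(S)$ is closed in $\Omega_c$. A closed set of zero $\calH^{n-1}$ measure does not disconnect $\Omega$. Thus $\Omega_c$ is connected, and (iii) follows.

If $X$ is narrow, then $\Omega\setminus\calS(u)$ is connected by (i). The stratum of $u$ is locally constant on this set, hence constant. There $u$ is a continuous weakly harmonic map into a smooth manifold, so it is smooth. This proves (iv).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:orbit}]
By Lemma \ref{lem:orbit}, $M/G$ is a narrow edge space. For a linear action, $u$ is continuous by Proposition \ref{prop:holder}(a). So Theorem \ref{thm:edge} applies in all three cases.
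\end{proof}

\begin{remark}
Both values of $k$ are sharp. The map $x\mapsto[\sqrt{x_1+ix_2}]$ into $\mathbb C/\{\pm1\}$ is minimizing, and its singular set is an $(n-2)$-plane. A two-dimensional cone of angle greater than $2\pi$ contains a line through the cone point. Composing this line with $x_1$ gives a minimizer which is singular on a hyperplane (compare the introduction of \cite{gs}).
\end{remark}

\begin{remark}
The factor $\rho^2$ in \eqref{eq:metric} cannot be replaced by $\rho^a$ with $1<a<2$. Following Hartman \cite{har}, give $\RR^2$ the metric $(1+|v|^a)^2dV^2+dv^2$, with $\{v=0\}$ as a closed stratum. The function
\[
V+\int_0^v\bigl(1-(1+|t|^a)^{-2}\bigr)^{1/2}\,dt
\]
has unit gradient, so its gradient lines are minimizing. Since $a<2$, one of them runs inside $\{v=0\}$ for negative times and then leaves it. Its composition with $x_1$ violates Theorem \ref{thm:edge}(iii).
\end{remark}

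\section{Appendix}
We give the covering arguments, which adapt those of \cite{nv} and \cite{dmsv}. The notation is that of Sections \ref{sec:hom} and \ref{sec:flat}.

\begin{theorem}[Theorem 3.4 in \cite{nv}]\label{thm:reif}
There are $\delta_R(n),C_R(n)>0$ with the following property. Let $\BB_{r_y}(y)$ be disjoint balls with $y\in\BB_t(p)$ and $r_y\leq t$, and let $\nu=\sum r_y^k\delta_y$, where $k\geq1$. Suppose that
\[
\int_{\BB_s(q)}\int_0^sD^k_\nu(x,\sigma)\,\frac{d\sigma}{\sigma}\,d\nu(x)\leq\delta_Rs^k\qquad\text{for all }\BB_s(q)\subset\BB_{2t}(p).
\]
Then $\sum r_y^k\leq C_Rt^k$.
\end{theorem}

\begin{lemma}\label{lem:pack}
There is $\delta_1>0$ such that the following holds for small $R$. Let $\BB_{r_y}(y)$ be finitely many disjoint balls with $y\in Z_0\cap\BB_R(p)$, $r_y\leq R$, and $\Phi(y,80R)-\Phi(y,r_y)\leq\delta_1$. Then $\sum r_y^k\leq C(n)R^k$.
\end{lemma}
\begin{proof}
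Suppose first that $k=0$. If $x\neq y$ were two centers, Proposition \ref{prop:flat} with $r=2|x-y|$ and \eqref{eq:W} would give $1\leq C\delta_1$. So for small $\delta_1$ there is at most one ball.

Let $k\geq1$ and $\nu_t=\sum_{r_y\leq t}r_y^k\delta_y$. We show that $\nu_t(\BB_t(q))\leq C_Rt^k$ for all $q$ and all $t=2^{-i}R$. This is trivial for small $t$. Assume it for all dyadic radii less than $t$. Then
\begin{equation}\label{eq:rough}
\nu_{\min\{s,t\}}(\BB_{2s}(q))\leq C_1(n)s^k\qquad\text{for all }q\text{ and all }s\leq2t .
\end{equation}
To see this, take a dyadic radius $s'\in(s/8,s/4]$. The atoms with $r_y\leq s'$ are controlled by the inductive hypothesis. There are at most $C(n)$ others, by disjointness.

Let $\nu$ be the restriction of $\nu_t$ to a ball of radius $t$. If $x\neq y$ are atoms with $|x-y|<\sigma$, then $r_x,r_y\leq\sigma$. So \eqref{eq:flat}, symmetry in $x$ and $y$, and \eqref{eq:rough} give, for $s\leq2t$,
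\[
\int_{\BB_s(q)}\int_0^sD^k_\nu\,\frac{d\sigma}{\sigma}\,d\nu\leq CC_1\int_{\BB_{2s}(q)}\int_{r_y}^sW(y,8\sigma)\,\frac{d\sigma}{\sigma}\,d\nu_{\min\{s,t\}}(y)\leq CC_1^2\delta_1s^k .
\]
The last step uses $W=r\Phi'$. For small $\delta_1$, Theorem \ref{thm:reif} completes the induction.
\end{proof}

\begin{proposition}\label{prop:cover}
There are $C,r_2>0$ such that, for $\varrho\leq r\leq r_2$, every $\varrho$-separated set $A\subset Z_0\cap\BB_r(p)$ has at most $C(r/\varrho)^k$ points.
\end{proposition}
\begin{proof}
Fix $\varrho$. Let $\mathcal P(\Gamma)$ be the supremum of $(\varrho/r)^k\#A$ over all such $r,p,A$ for which $\Phi(y,80r)\leq\Gamma$ on $A$. This number is finite, and it is zero for $\Gamma<0$. We must bound $\mathcal P(\Lambda)$ independently of $\varrho$.

Let $\tau\in(0,\frac1{10})$, to be chosen later. Take $\delta'$ from Lemma \ref{lem:span} with $\delta=\delta_1/2$, and put $\delta_2=\min\{\delta'/2,\delta_1/4\}$. Let $A$ be admissible for $\mathcal P(\Gamma)$. For $y\in A$, let $s_y$ be the least $s\in[\varrho,r]$ with $\Phi(y,s)\geq\Gamma-\delta_1$, and let $s_y=r$ if there is none.

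By Vitali's lemma, there is $A'\subset A$ such that the balls $\BB_{s_x}(x)$, $x\in A'$, are disjoint and the balls $\BB_{5s_x}(x)$ cover $A$. At most $C(n)$ of them have $s_x=r$, and Lemma \ref{lem:pack} applies to the others. Hence
\begin{equation}\label{eq:sum}
\sum_{x\in A'}s_x^k\leq C(n)r^k .
\end{equation}

If $s_x=\varrho$, then $\BB_{5s_x}(x)$ contains at most $C(n)$ points of $A$. Otherwise $\Phi(x,s_x)\leq\Gamma-\delta_1$, and we consider
\[
F_x=\{y\in A\cap\BB_{5s_x}(x):\Phi(y,s_x)>\Gamma-\delta_2\}.
\]
By \eqref{eq:W}, $W(y,40s_x)\leq\delta'$ on $F_x$. If points of $F_x$ $5\tau s_x$-effectively spanned a $k$-plane, Lemma \ref{lem:span} would give
\[
\Phi(x,s_x)\geq\Gamma-\delta_2-\delta_1/2>\Gamma-\delta_1,
\]
which is false. So $F_x$ lies within distance $5\tau s_x$ of a $(k-1)$-plane, and it is empty if $k=0$. It can therefore be covered by $C(n)\tau^{1-k}$ balls of radius $10\tau s_x$.

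The remaining points of $A\cap\BB_{5s_x}(x)$ are covered by $C(n)$ balls of radius $s_x/80$. In each of these they are admissible for $\mathcal P(\Gamma-\delta_2)$, provided that the radius is at least $\varrho$. Any ball of radius less than $\varrho$ contains at most $C(n)$ points of $A$. In all cases,
\[
\#\bigl(A\cap\BB_{5s_x}(x)\bigr)\leq(s_x/\varrho)^k\bigl(C(n,\tau)+C(n)\tau\,\mathcal P(\Gamma)+C(n)\mathcal P(\Gamma-\delta_2)\bigr).
\]
Sum over $x$ using \eqref{eq:sum}, and choose $\tau=\tau(n)$ small enough to absorb the middle term. We obtain
\[
\mathcal P(\Gamma)\leq C(n)\bigl(1+\mathcal P(\Gamma-\delta_2)\bigr).
\]
Applying this $\lceil\Lambda/\delta_2\rceil+1$ times bounds $\mathcal P(\Lambda)$.
\end{proof}

\begin{thebibliography}{DMSV}

\bibitem[ACM]{acm} K. Akutagawa, G. Carron, and R. Mazzeo, \emph{The Yamabe problem on stratified spaces}, Geom. Funct. Anal. \textbf{24} (2014).

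\bibitem[Alm]{alm} F. J. Almgren, \emph{Almgren's big regularity paper}, World Scientific, 2000.

\bibitem[Alp]{alp} O. Alper, \emph{Rectifiability of line defects in liquid crystals with variable degree of orientation}, Arch. Ration. Mech. Anal. \textbf{228} (2018).

\bibitem[AT]{at} J. Azzam and X. Tolsa, \emph{Characterization of $n$-rectifiability in terms of Jones' square function: Part II}, Geom. Funct. Anal. \textbf{25} (2015).

\bibitem[BJL]{bjl} R. Bhatia, T. Jain, and Y. Lim, \emph{On the Bures--Wasserstein distance between positive definite matrices}, Expo. Math. \textbf{37} (2019).

\bibitem[BD]{bd} C. Breiner and B. K. Dees, \emph{Rectifiability of the singular strata for harmonic maps to Euclidean buildings}, arXiv:2502.14049.

\bibitem[DM]{dm} G. Daskalopoulos and C. Mese, \emph{On the singular set of harmonic maps into DM-complexes}, Mem. Amer. Math. Soc. \textbf{239} (2016).

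\bibitem[Dee]{dees} B. K. Dees, \emph{Rectifiability of the singular set of harmonic maps into buildings}, J. Geom. Anal. \textbf{32} (2022).

\bibitem[DMSV]{dmsv} C. De Lellis, A. Marchese, E. Spadaro, and D. Valtorta, \emph{Rectifiability and upper Minkowski bounds for singularities of harmonic $Q$-valued maps}, Comment. Math. Helv. \textbf{93} (2018).

\bibitem[Gia]{gia} M. Giaquinta, \emph{Multiple integrals in the calculus of variations and nonlinear elliptic systems}, Princeton University Press, 1983.

\bibitem[GS]{gs} M. Gromov and R. Schoen, \emph{Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one}, Publ. Math. IH\'ES \textbf{76} (1992).

\bibitem[HS]{hs} A. Halavati and L. Spolaor, \emph{Carleman estimates for stationary $Q$-valued maps: a variational approach}, arXiv:2508.14388.

\bibitem[HL]{hl} R. Hardt and F.-H. Lin, \emph{Harmonic maps into round cones and singularities of nematic liquid crystals}, Math. Z. \textbf{213} (1993).

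\bibitem[Har]{har} P. Hartman, \emph{On the local uniqueness of geodesics}, Amer. J. Math. \textbf{72} (1950).

\bibitem[HKST]{hkst} J. Heinonen, P. Koskela, N. Shanmugalingam, and J. Tyson, \emph{Sobolev spaces on metric measure spaces}, Cambridge University Press, 2015.

\bibitem[HKW]{hkw} S. Hildebrandt, H. Kaul, and K.-O. Widman, \emph{An existence theorem for harmonic mappings of Riemannian manifolds}, Acta Math. \textbf{138} (1977).

\bibitem[Hir]{hir} J. Hirsch, \emph{Partial H\"older continuity for $Q$-valued energy minimizing maps}, Comm. Partial Differential Equations \textbf{41} (2016).

\bibitem[HSV]{hsv} J. Hirsch, S. Stuvard, and D. Valtorta, \emph{Rectifiability of the singular set of multiple valued energy minimizing harmonic maps}, Trans. Amer. Math. Soc. \textbf{371} (2019).

\bibitem[Kle]{kle} B. Kleiner, \emph{Riemannian four-manifolds with nonnegative curvature and continuous symmetry}, Ph.D. thesis, University of California, Berkeley, 1990.

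\bibitem[KS]{ks} N. Korevaar and R. Schoen, \emph{Sobolev spaces and harmonic maps for metric space targets}, Comm. Anal. Geom. \textbf{1} (1993).

\bibitem[KW]{kw} B. Krummel and N. Wickramasekera, \emph{Fine properties of branch point singularities: Dirichlet energy minimizing multi-valued functions}, arXiv:1711.06222.

\bibitem[LS]{ls} U. Lang and T. Schlichenmaier, \emph{Nagata dimension, quasisymmetric embeddings, and Lipschitz extensions}, Int. Math. Res. Not. (2005), no. 58.

\bibitem[LW]{lw} A. Lytchak and S. Wenger, \emph{Area minimizing discs in metric spaces}, Arch. Ration. Mech. Anal. \textbf{223} (2017).

\bibitem[Mor]{mor} C. B. Morrey, \emph{Multiple integrals in the calculus of variations}, Springer, 1966.

\bibitem[NV]{nv} A. Naber and D. Valtorta, \emph{Rectifiable-Reifenberg and the regularity of stationary and minimizing harmonic maps}, Ann. of Math. \textbf{185} (2017).

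\bibitem[Sch]{sch} R. Schoen, \emph{Analytic aspects of the harmonic map problem}, Seminar on nonlinear partial differential equations, Springer, 1984.

\bibitem[Sim]{sim} L. Simon, \emph{Theorems on regularity and singularity of energy minimizing maps}, Birkh\"auser, 1996.

\bibitem[SS]{ss} I. Stoner and Y. Sun, \emph{Rectifiability of the singular strata for harmonic maps to DM-complexes}, arXiv:2609.00183.

\bibitem[Sze]{sze} G. Sz\'ekelyhidi, \emph{Minimal hypersurfaces with cylindrical tangent cones}, arXiv:2107.14786.

\end{thebibliography}
\end{document}
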